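\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\title[De Giorgi's theorem for $p$-Laplace systems]
{De Giorgi's theorem for $p$-Laplace systems with degenerate weights}
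\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove H\"older continuity and global Morrey estimates of the gradient for the vectorial $p$-Laplacian with a measurable, degenerate matrix weight. Neither the weight nor the boundary is subject to a smallness condition. The results hold for any number of components if $2<p\le4$ and $(n-3)(p-2)<2$. In particular, for uniformly elliptic coefficients in dimensions $n\le4$, De Giorgi's theorem extends to the $p$-Laplace system for every $p\ge2$. The main new tool is an endpoint div--curl inequality for non-linear operators with measurable coefficients.
\end{abstract}

\keywords{degenerate weight; measurable coefficients; $p$-Laplace system; H\"older continuity}
\subjclass[2020]{35J92, 35J70, 35J47, 35B65}
\maketitle

\section{Introduction}

The subject of this paper is the degenerate elliptic system
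\begin{equation}\label{eq:hom}
 -\diver\big(|\bM(x)\nabla u|^{p-2}\bM^2(x)\nabla u\big)=0
\end{equation}
and the associated Dirichlet problem
\begin{equation}\label{eq:dir}
\begin{aligned}
 -\diver\big(|\bM\nabla u|^{p-2}\bM^2\nabla u\big)&=-\diver\big(|\bM F|^{p-2}\bM^2F\big)&&\text{in }\Omega,\\
 u&=0&&\text{on }\partial\Omega.
\end{aligned}
\end{equation}
The unknown $u=(u^1,\dots,u^N)$ is vector-valued, $\Omega\subset\R^n$ is open and $n\ge2$. Matrices act on each $\nabla u^i$ separately, so that $|\bM\nabla u|^2=\sum_i|\bM\nabla u^i|^2$. The weight $\bM\colon\R^n\to\R^{n\times n}$ is measurable, symmetric and positive definite almost everywhere. In terms of the spectral norm, we assume and set
\begin{equation}\label{eq:M}
 |\bM(x)|\,|\bM^{-1}(x)|\le\Lambda,\qquad \omega:=|\bM|,\qquad d\mu:=\omega^p\,dx.
\end{equation}

For $N=1$, Balci, Byun, Diening and Lee \cite{BBDL} showed that $|F|\omega\in L^q$ implies $|\nabla u|\omega\in L^q$ for $q\ge p$, building on the local theory of \cite{BDGP}. They assume that the $\mathrm{BMO}$ seminorm of $\log\bM$ and the Lipschitz constant of $\partial\Omega$ are at most $\delta/q$, and this order is optimal. We ask which regularity is left when both smallness conditions are dropped.

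Let us begin with the scalar case, where the answer is classical. Solutions are H\"older continuous by De Giorgi's theorem \cite{DG57} and its extensions to Muckenhoupt weights \cite{FKS,HKM}. The same holds for $N\ge2$ and $p=2$, because \eqref{eq:hom} then decouples.

For $N\ge2$ and $p\ne2$ the components are coupled through $|\bM\nabla u|^{p-2}$. General systems have singular solutions \cite{DG68}, but solutions of \eqref{eq:hom} with constant $\bM$ are $C^{1,\alpha}$ by Uhlenbeck's theorem \cite{Uhl}; see \cite{GW} for recent results at smooth boundaries. That proof differentiates the system, so it reaches other weights only by perturbation. For measurable, uniformly elliptic coefficients, solutions are locally bounded \cite{Mei}. Gehring's lemma makes them continuous if $p>n-\varepsilon$, with $\varepsilon$ depending on the ellipticity \cite{Giu}. Behn, Diening, Nowak and Scharle \cite{BDNS} carry the first half of De Giorgi's method, local boundedness, over to vectorial problems and raise the question of H\"older continuity. Ok \cite{Ok} answers it for autonomous systems. We know of no published theorem that gives everywhere continuity for \eqref{eq:hom} when $N\ge2$, $2<p<n$ and $\Lambda$ is arbitrary.

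We prove such a theorem under the assumptions
\begin{equation}\label{eq:range}
 2<p\le4,\qquad (n-3)(p-2)<2,\qquad \omega^p\in\cA_{p/2},
\end{equation}
where $\cA_s$ is the Muckenhoupt class. Nothing beyond \eqref{eq:M} is required of the anisotropic part $\bM/\omega$. We write $\osc_Bu$ for the diameter of the essential range of $u$ on $B$.

\begin{theorem}[Local case]\label{thm:loc}
Assume \eqref{eq:M} and \eqref{eq:range}. There are $\alpha\in(0,1)$ and $c$, depending only on $n,N,p,\Lambda$ and $[\omega^p]_{\cA_{p/2}}$, such that every weak solution $u\in W^{1,p}_\omega(B_R;\R^N)$ of \eqref{eq:hom} satisfies
\begin{equation}\label{eq:loc}
 \osc_{B_r}u\le c\Big(\frac rR\Big)^\alpha\Big(\fint_{B_R}|u|^p\,d\mu\Big)^{1/p}\qquad\text{for }0<r\le R/2.
\end{equation}
In particular, $u$ is locally H\"older continuous, and bounded solutions on $\R^n$ are constant.
\end{theorem}

In low dimensions this covers all the exponents that lie between the linear case and the Sobolev embedding.

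\begin{corollary}\label{cor:four}
Let $n\le4$, $p\ge2$ and $N\ge1$. If $\bM$ and $\bM^{-1}$ are bounded and measurable, then every weak solution of \eqref{eq:hom} is locally H\"older continuous.
\end{corollary}

For the global result we use the following class of domains. It contains all bounded Lipschitz domains, however large the Lipschitz constant.

\begin{definition}
A bounded open set $\Omega$ has \emph{$\nu$-thick complement}, $\nu>0$, if $|B_r(x)\setminus\Omega|\ge\nu|B_r(x)|$ for all $x\in\partial\Omega$ and $r>0$.
\end{definition}

We extend functions on $\Omega$ by zero and use the Morrey norms
\[
 \|F\|_{(\beta)}:=\sup_{x\in\R^n,\,r>0}r^{1-\beta}\Big(\fint_{B_r(x)}|F|^p\,d\mu\Big)^{1/p}.
\]
On this scale, maximal regularity holds without smallness.

\begin{theorem}[Global case]\label{thm:glob}
Assume \eqref{eq:M} and \eqref{eq:range}, and let $\Omega$ have $\nu$-thick complement. There is $\alpha\in(0,1)$, depending only on $n,N,p,\Lambda,[\omega^p]_{\cA_{p/2}}$ and $\nu$, such that for $0<\beta<\alpha$ the weak solution $u\in W^{1,p}_{0,\omega}(\Omega;\R^N)$ of \eqref{eq:dir} satisfies
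\begin{equation}\label{eq:glob}
 [u]_{C^{0,\beta}(\overline\Omega)}+\|\nabla u\|_{(\beta)}\le c\,\|F\|_{(\beta)}.
\end{equation}
The constant $c$ depends only on the same quantities and on $\beta$.
\end{theorem}

The proof shows that the convex hull of $u(B_r)$ shrinks with $r$, a strategy used for diagonal systems by Caffarelli \cite{Caf}. Each projection $u\cdot e$ solves a linear equation whose coefficient has size $|\nabla u|^{p-2}$, and this can be much larger than $|\nabla(u\cdot e)|^{p-2}$. De Giorgi's lemma therefore deteriorates on flat caps of the hull. If the diameter of a cap is $Q$ times its depth, then averaging over directions only provides caps whose preimage has measure about $Q^{-1}$. So we need De Giorgi's lemma with a threshold $Q^{-\gamma}$ for some $\gamma<1$.

To reach this threshold we show that a thin set cannot carry much of the flux $|\nabla u|^{p-1}$. The relevant estimate, Proposition~\ref{prop:divcurl}, bounds a field in $L^{p-1}$ in terms of its non-linear divergence in $L^1$ and its curl in $L^{p/2}$. It extends the estimates for measure data of \cite{BG,DHM} to fields that are not gradients. Its proof puts the maximal function of the vector potential into the test function, and controls the resulting errors by a pointwise interpolation inequality of the type studied in \cite{MS}. We also borrow from Bella and Sch\"affner \cite{BS} the idea of letting cut-off functions vary only on well chosen spheres.

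Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:main} contains the div--curl inequality and the proofs of the theorems. Section~\ref{sec:sharp} examines the conclusions and the hypotheses.

\section{Notation and Preliminary Results}\label{sec:prelim}

Throughout Sections~\ref{sec:prelim} and~\ref{sec:main} we assume \eqref{eq:M} and \eqref{eq:range}. Constants $c$ depend only on $n,N,p,\Lambda$ and $[\omega^p]_{\cA_{p/2}}$, and also on $\nu$ where it is assumed. We write $\|\cdot\|_s$ for the norm of $L^s(\R^n,\mu)$, $\cM f$ for the centered Hardy--Littlewood maximal function of $|f|$ with respect to Lebesgue measure, and $\chi:=\frac n{n-1}$. Our assumptions are invariant under translations, dilations and multiplication of $\bM$ by a positive constant.

\subsection{Muckenhoupt Weights}
We use the following standard consequences of $\omega^p\in\cA_{p/2}$; see \cite[Chapter~7]{Gra} and \cite{FKS}. The measure $\mu$ is doubling, and there is $\kappa>0$ such that for all balls $B$ and measurable $E\subset B$
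\begin{equation}\label{eq:Ap}
 \fint_B|f|\,dx\le c\Big(\fint_B|f|^{p/2}\,d\mu\Big)^{2/p},\qquad
 \frac{\mu(E)}{\mu(B)}\le c\Big(\frac{|E|}{|B|}\Big)^\kappa.
\end{equation}
For $p/2\le s\le p$, the operators $\cM$ and $\nabla^2\Delta^{-1}$ are bounded on $L^s(\mu)$, and
\begin{equation}\label{eq:SP}
 \Big(\fint_{B_r}\Big|f-\fint_{B_r}f\,d\mu\Big|^{s\chi}d\mu\Big)^{\frac1{s\chi}}
 \le c\,r\Big(\fint_{B_r}|\nabla f|^s\,d\mu\Big)^{\frac1s}.
\end{equation}
The mean value in \eqref{eq:SP} can be omitted if $f$ has compact support in $B_r$ or vanishes on a fixed fraction of $B_r$. Note that $s=p-1$ is allowed. The space $W^{1,p}_\omega$ consists of the weakly differentiable $u$ with $u,\nabla u\in L^p(\mu)$, and $W^{1,p}_{0,\omega}$ is the closure of $C_c^\infty$ in it.

\subsection{Solutions and Basic Estimates}
Let $\cA(x,\xi):=|\bM\xi|^{p-2}\bM^2\xi$ for $\xi=(\xi^1,\dots,\xi^N)\in(\R^n)^N$. Its components are
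\begin{equation}\label{eq:C}
 \cA^i(x,\xi)=\omega^p\,\bC(x,\xi)\,\xi^i,\qquad
 \Lambda^{-p}|\xi|^{p-2}\mathrm{Id}\le\bC(x,\xi)\le|\xi|^{p-2}\mathrm{Id},
\end{equation}
with a symmetric matrix $\bC$ that does not depend on $i$.

To treat interior and boundary points together, we call $u\in W^{1,p}_\omega(B;\R^N)$ a \emph{solution in the ball $B$ relative to $\Omega$} if it solves \eqref{eq:hom} weakly in $\Omega\cap B$, vanishes in $B\setminus\Omega$, and $\eta u\in W^{1,p}_{0,\omega}(\Omega\cap B)$ for all $\eta\in C_c^\infty(B)$. Then $\eta\,\Theta(u)$ is an admissible test function whenever $\eta$ is Lipschitz with compact support in $B$ and $\Theta$ is Lipschitz with $\Theta(0)=0$. If $B\subset\Omega$, this is an ordinary solution and constants may be subtracted from it.

\begin{lemma}\label{lem:bdd}
A solution in $B_r$ relative to $\Omega$ satisfies
\[
 \sup_{B_{r/2}}|u|+r\Big(\fint_{B_{r/2}}|\nabla u|^p\,d\mu\Big)^{1/p}\le c\Big(\fint_{B_r}|u|^p\,d\mu\Big)^{1/p}.
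\]
\end{lemma}

\begin{proof}
This is the usual argument, compare \cite{Mei}. Test with $\eta^p\min\{|u|,m\}^bu$, where $b\ge0$. By \eqref{eq:C}, the term in which the derivative falls on the minimum is a nonnegative multiple of $\bC\nabla|u|\cdot\nabla|u|$. We drop it, use Young's inequality and let $m\to\infty$ to get
\[
 \int\eta^p|u|^b|\nabla u|^p\,d\mu\le c\int|u|^{p+b}|\nabla\eta|^p\,d\mu.
\]
The case $b=0$ is the gradient bound. Moser's iteration with \eqref{eq:SP} gives the bound for $|u|$.
\end{proof}

\subsection{Pointwise Interpolation}
We need the following variant of the inequalities in \cite{MS}.

\begin{lemma}\label{lem:interp}
If $f\in W^{2,1}_{\mathrm{loc}}(\R^n)$, then $(\cM\nabla f)^2\le c\,\cM f\;\cM\nabla^2f$ wherever both factors on the right are finite.
\end{lemma}

\begin{proof}
All balls are centered at the given point $x$. For $0<R\le r$, the interpolation inequality in $W^{2,1}(B_r)$ gives
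\begin{equation}\label{eq:interp}
 \fint_{B_r}|\nabla f|\,dy\le c\big(R\,\cM\nabla^2f(x)+R^{-1}\cM f(x)\big).
\end{equation}
For $r<R$, Poincar\'e's inequality on dyadic balls shows that the means of $|\nabla f|$ over $B_r$ and $B_R$ differ by at most $cR\,\cM\nabla^2f(x)$. Hence \eqref{eq:interp} holds for all $r,R>0$. Take the supremum in $r$ and the infimum in $R$.
\end{proof}

\subsection{Caps of Convex Sets}
Let $K\subset\R^N$ be compact and convex, with support function $h(e):=\max_{y\in K}y\cdot e$. For $e\in\R^N$ and $t>0$ put
\[
 K(e,t):=\{y\in K:y\cdot e\ge h(e)-t\},\qquad Q(e,t):=1+t^{-1}\diam K(e,t).
\]
A point $y\in K$ is a \emph{vertex} if its normal cone $\{e:y\cdot e=h(e)\}$ has interior points. These interiors are disjoint for different $y$, so there are at most countably many vertices.

\begin{lemma}\label{lem:caps}
Let $0\in K\ne\{0\}$, and let $\pi$ be a probability measure on $K$ with $\pi(\{y\})=0$ for every vertex $y\ne0$. For all $\gamma\in(0,1)$ and $\epsilon>0$ there are a unit vector $e$ and $t\in(0,h(e))$ with
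\[
 \pi(K(e,t))\,Q(e,t)^\gamma<\epsilon.
\]
\end{lemma}

\begin{proof}
For $y\in K$ and $t\ge0$ the set $\cC(y,t):=\{e:|e|\le1,\ h(e)-y\cdot e\le t\}$ is convex. Let $t>0$, suppose that $\overline B_\rho(e)\subset\cC(y,t)$, and let $y'\in K(e,t)$, $y'\ne y$. With $e':=e+\rho\frac{y'-y}{|y'-y|}$ we have
\[
 t\ge h(e')-y\cdot e'\ge(y'-y)\cdot e'\ge-t+\rho|y'-y|.
\]
Thus $Q(e,t)\le5/\dist(e,\partial\cC(y,t))$ on $\cC(y,t)$. In a convex subset of the unit ball, the points within distance $\rho$ of the boundary have measure at most $c\rho$. Consequently $\int_{\cC(y,t)}Q(e,t)^{\gamma'}de\le C(N,\gamma')$ for a fixed $\gamma'\in(\gamma,1)$.

Choose $h_0>0$ so that $\cE:=\{e:|e|\le1,\ h(e)>h_0\}$ has positive measure. By Fubini's theorem and H\"older's inequality,
\[
 \int_\cE\pi(K(e,t))\,Q(e,t)^\gamma\,de\le C\int_K|\cE\cap\cC(y,t)|^{1-\gamma/\gamma'}\,d\pi(y).
\]
As $t\to0$, the sets $\cC(y,t)$ decrease to $\cC(y,0)$. The set $\cE\cap\cC(y,0)$ is empty for $y=0$, and it is a null set if $y$ is not a vertex. So the right-hand side tends to zero. This gives $e\in\cE$ and $t<h_0$ with the required inequality. Dividing $e$ and $t$ by $|e|$ leaves the cap unchanged and does not increase $Q(e,t)$.
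\end{proof}

\section{H\"older Continuity and Global Morrey Estimates}\label{sec:main}

\subsection{An Endpoint Div--Curl Inequality}
For a field $G=(G_1,\dots,G_n)$ with $G_k\colon\R^n\to\R^N$ we write $\curl G:=(\partial_jG_k-\partial_kG_j)_{j,k}$.

\begin{proposition}[Div--curl inequality]\label{prop:divcurl}
Let $B$ be a ball of radius $r$, and let $G\in L^p(\mu)$ vanish outside a measurable set $U\subset B$. Suppose that, as distributions on $\R^n$,
\[
 \diver\cA(\cdot,G)=f\in L^1(\R^n),\qquad \curl G=H_1+H_2,
\]
where $H_1\in L^{p/2}(\mu)$ and $H_2\in L^{p-1}(\mu)$ vanish outside $B$. Then
\begin{equation}\label{eq:divcurl}
 \int|G|^{p-1}\,d\mu\le c\,r\Big(\frac{\mu(U)}{\mu(B)}\Big)^{\frac1{n(p-1)}}T,
\end{equation}
where
\[
 T:=\int|f|\,dx+\|G\|_p^{p-2}\|H_1\|_{p/2}+\|G\|_{p-1}^{p-2}\|H_2\|_{p-1}.
\]
\end{proposition}

\begin{proof}
We may assume $r=1$, $\mu(B)=1$ and $G\not\equiv0$. By \eqref{eq:Ap}, $G\in L^2(\R^n)$.

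\textbf{Step 1.} \emph{Hodge decomposition.} Let $\Gamma$ be the fundamental solution of $\Delta$ and
\[
 \phi:=\sum_j\partial_j\Gamma*G_j,\qquad \Psi_{jk}:=\partial_j\Gamma*G_k-\partial_k\Gamma*G_j.
\]
Then $G_k=\partial_k\phi+\sum_j\partial_j\Psi_{jk}$ and $\nabla^2\Psi=\nabla^2\Delta^{-1}(H_1+H_2)$. H\"older's inequality and the weighted bounds for $\cM$ and $\nabla^2\Delta^{-1}$ give
\begin{equation}\label{eq:errT}
 \int|G|^{p-2}\,\cM\nabla^2\Psi\,d\mu\le cT.
\end{equation}

Put $Z:=|\phi|+\cM\Psi$. Since $\cM(|\cdot|^{1-n})\le c|\cdot|^{1-n}$, we have $Z\le c\,|\cdot|^{1-n}*|G|$, and hence $Z\le c\,\cM G$ on $B$. The operator $\cM$ is sublinear and commutes with translations. Difference quotients therefore show, as in \cite{Kin}, that $\cM\Psi$ is weakly differentiable with $|\nabla\cM\Psi|\le c\,\cM\nabla\Psi$. So $\phi,\cM\Psi\in W^{1,p}_\omega$ locally, and $\|\nabla Z\|_{p-1}\le c\|G\|_{p-1}$. By \eqref{eq:SP},
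\begin{equation}\label{eq:Z}
 \Big(\int_BZ^q\,d\mu\Big)^{1/q}\le cS,\qquad q:=(p-1)\chi,\quad S:=\|G\|_{p-1}.
\end{equation}

\textbf{Step 2.} \emph{Energy on the sublevel sets of $Z$.} Fix $\lambda>0$ and define
\[
 Y:=(\phi,\lambda+\cM\Psi)\in\R^{N+1},\qquad P:=\frac1{|Y|}\Big(\mathrm{Id}-\frac{Y\otimes Y}{|Y|^2}\Big).
\]
Let $\widehat G$ be $G$ with a zero $(N+1)$-st component appended. By Step~1,
\[
 \nabla Y=\widehat G+\Xi\qquad\text{with}\qquad|\Xi|\le c\,\cM\nabla\Psi.
\]
At each point consider the symmetric, positive semidefinite form
\[
 \langle\xi,\tilde\xi\rangle:=\sum_{i,l=1}^{N+1}P_{il}\;\bC(x,G)\xi^i\cdot\tilde\xi^l.
\]
The function $\psi:=\phi/|Y|$ consists of the first $N$ components of $Y/|Y|$, whose gradient is $P\nabla Y$. Thus
\begin{equation}\label{eq:form}
 \omega^{-p}\cA(x,G):\nabla\psi=\langle\widehat G,\widehat G+\Xi\rangle\ge\tfrac12\langle\widehat G,\widehat G\rangle-\tfrac12\langle\Xi,\Xi\rangle.
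\end{equation}
The upper left $N\times N$ block of $P$ is at least $(\lambda+\cM\Psi)^2|Y|^{-3}\mathrm{Id}$. Where $Z\le\lambda$ we have $|Y|\le2\lambda$, and so $|G|^p\le c\lambda\langle\widehat G,\widehat G\rangle$. On the other hand, $|Y|\ge\cM\Psi$ and Lemma~\ref{lem:interp} imply
\[
 \langle\Xi,\Xi\rangle\le c\,|G|^{p-2}\frac{(\cM\nabla\Psi)^2}{|Y|}\le c\,|G|^{p-2}\cM\nabla^2\Psi\qquad\text{a.e.}
\]
Since $|\psi|\le1$ and $\psi$ is locally in $W^{1,p}_\omega$, mollification gives $\int\cA(x,G):\nabla\psi\,dx\le\int|f|\,dx$. Together with \eqref{eq:form} and \eqref{eq:errT} this yields
\begin{equation}\label{eq:sublevel}
 \int_{\{Z\le\lambda\}}|G|^p\,d\mu\le c\lambda T\qquad\text{for all }\lambda>0.
\end{equation}

\textbf{Step 3.} \emph{Summation.} Let $\lambda_j:=2^jS\mu(U)^{-1/q}$. Split $U$ into $U_0:=U\cap\{Z\le\lambda_0\}$ and $U_j:=U\cap\{\lambda_{j-1}<Z\le\lambda_j\}$ for $j\ge1$. By \eqref{eq:Z}, $\mu(U_j)\le c\,2^{-jq}\mu(U)$. H\"older's inequality, \eqref{eq:sublevel} and $q>p-1$ give
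\[
 S^{p-1}\le c\sum_{j\ge0}(\lambda_jT)^{\frac{p-1}p}\big(2^{-jq}\mu(U)\big)^{\frac1p}\le c\,(ST)^{\frac{p-1}p}\mu(U)^{\frac1{np}}.
\]
Raising this to the power $\frac p{p-1}$ and dividing by $S$ proves \eqref{eq:divcurl}.
\end{proof}

\subsection{Caccioppoli Inequalities on a Cap}
Let $u$ be a bounded solution in $B_2$ relative to $\Omega$. Suppose that a unit vector $e$, a point $y_*\in\R^N$ and numbers $h\ge t>0$, $Q\ge1$ satisfy
\begin{equation}\label{eq:cap}
 u\cdot e\le h\ \text{ in }B_2,\qquad |u-y_*|\le Qt\ \text{ in }U:=\{x\in B_2:u(x)\cdot e>h-t\}.
\end{equation}
We use the normalized quantities
\[
 z:=\frac{u\cdot e-h+t}t,\qquad \tilde u:=\frac{u-y_*}t,\qquad g:=|\nabla\tilde u|.
\]
Then $z\le1$, $U=\{z>0\}$ and $|\nabla z|\le g$. Since $h\ge t$, we have $z\le0$ where $u=0$. This makes all test functions below admissible.

\begin{lemma}[Caccioppoli inequalities]\label{lem:cacc}
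Assume \eqref{eq:cap}. Let $v:=(z-k)_+$ with $0\le k<1$, and let $\eta\ge0$ be Lipschitz with compact support in $B_2$. Then
\begin{align}
 \int\eta^2\big(g^{p-2}|\nabla v|^2+Q^{-2}v^2g^p\big)\,d\mu&\le c\int v^2g^{p-2}|\nabla\eta|^2\,d\mu,\label{eq:C1}\\
 \int\eta^pv^2g^p\,d\mu&\le cQ^p\int v^2|\nabla\eta|^p\,d\mu.\label{eq:C2}
\end{align}
\end{lemma}

\begin{proof}
Testing with $\eta^2ve$ and using \eqref{eq:C} bounds the first term in \eqref{eq:C1}. Testing with $(\eta v)^2\tilde u$ gives
\[
 \int(\eta v)^2g^p\,d\mu\le cQ\int\eta v\,g^{p-1}|\nabla(\eta v)|\,d\mu.
\]
By the Cauchy--Schwarz inequality, the left-hand side is at most $cQ^2\int g^{p-2}|\nabla(\eta v)|^2\,d\mu$. This completes \eqref{eq:C1}. For \eqref{eq:C2}, replace $\eta$ by $\eta^{p/2}$ and apply Young's inequality.
\end{proof}

\subsection{De Giorgi's Lemma on a Cap}

\begin{proposition}[Removal of a cap]\label{prop:cap}
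There are $\gamma=\gamma(n,p)\in(0,1)$ and $Q_0\ge1$, the latter with the same dependence as $c$, such that the following holds. If \eqref{eq:cap} is satisfied with $Q\ge Q_0$ and $|U|\le Q^{-\gamma}$, then $u\cdot e\le h-t/4$ in $B_{1/2}$.
\end{proposition}

\begin{proof}
The inequality $(n-3)(p-2)<2$ is equivalent to $\frac{p-2}{2(p-1)}<\frac1{n-1}$. Fix $a$ strictly between these two numbers, and then $\varepsilon\in(0,a)$, so that
\[
 \delta:=2a-\frac{p-2}{p-1}>0,\qquad \gamma:=(n-1)a+2\varepsilon<1.
\]
Fix an integer $J$ with $J\delta>(n+1)p$. Set $\ell:=Q^{-a}$ and $L:=Q^\varepsilon$, and normalize $\mu(B_2)=1$. For $0\le j\le J$ let
\[
 k_j:=\frac18+\frac j{8J},\qquad r_j:=\frac32-\frac j{2J},\qquad v_j:=(z-k_j)_+,
\]
\[
 I_j:=\int_{B_{r_j}}\big(g^{p-2}|\nabla v_j|^2+Q^{-2}v_j^2g^p\big)\,d\mu.
\]
From \eqref{eq:C2} with $k=0$ we get
\begin{equation}\label{eq:I0}
 I_0\le2\int_{B_{3/2}\cap\{z>1/8\}}g^p\,d\mu\le cQ^p.
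\end{equation}
In Steps 1--3 we fix $j<J$ and show that, for large $Q$,
\begin{equation}\label{eq:rec}
 I_{j+1}\le cQ^{-\delta}\big(I_j+2^{-L/3}Q^p\big).
\end{equation}

\textbf{Step 1.} \emph{Balls in which $U$ is sparse.} Let $\zeta:=\min\{1,\,16J(z-k_j-\frac1{16J})_+\}$. Then $\zeta=1$ where $v_{j+1}>0$, and $v_j\ge\frac1{16J}$ where $\zeta>0$. Define measures on $B_{r_j}$ by
\[
 d\mathsf S:=(\zeta g)^{p-1}d\mu,\qquad d\mathsf E:=\mathbf 1_{\{\zeta>0\}}g^p\,d\mu,\qquad d\mathsf D:=g^{p-2}|\nabla\zeta|^2\,d\mu,
\]
and put $\mathsf T:=Q^{-1}\mathsf E+Q\,\mathsf D$. By the definition of $I_j$, the bound $|\nabla\zeta|\le cg$ and \eqref{eq:I0},
\begin{equation}\label{eq:mass}
 \mathsf T(B_{r_j})\le cQI_j,\qquad \int_{B_{r_j}}|\nabla\zeta|^p\,d\mu\le cI_j,\qquad \mathsf S(B_{r_j})\le cQ^{p-1}.
\end{equation}

Let $B=B_{2\ell}(x)\subset B_{r_j}$ satisfy $|U\cap B|\le\theta|B|$, with $\theta\le\frac12$ to be chosen. Take $\eta\in C_c^\infty(B)$ with $0\le\eta\le1$, $\eta=1$ on $B_\ell(x)$ and $|\nabla\eta|\le c/\ell$. For $G:=\eta\zeta\nabla\tilde u$, the system and the homogeneity of $\cA$ give
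\[
 \diver\cA(\cdot,G)=\cA(\cdot,\nabla\tilde u)\,\nabla(\eta\zeta)^{p-1}=:f,\qquad
 \curl G=\eta\,\nabla\zeta\wedge\nabla\tilde u+\zeta\,\nabla\eta\wedge\nabla\tilde u=:H_1+H_2.
\]
We have
\[
 \int|f|\,dx+\|G\|_{p-1}^{p-2}\|H_2\|_{p-1}\le c\,\mathsf E(B)^{\frac12}\mathsf D(B)^{\frac12}+c\,\ell^{-1}\mathsf S(B).
\]
Next, $g|\nabla\zeta|=(g^{p-2}|\nabla\zeta|^2)^{1/2}g^{(4-p)/2}$. Since $p\le4$, H\"older's inequality gives $\|H_1\|_{p/2}\le c\,\mathsf D(B)^{1/2}\mathsf E(B)^{(4-p)/(2p)}$, and so
\[
 \|G\|_p^{p-2}\|H_1\|_{p/2}\le c\,\mathsf E(B)^{\frac12}\mathsf D(B)^{\frac12}\le c\,\mathsf T(B).
\]
Proposition~\ref{prop:divcurl} and \eqref{eq:Ap} now show that $\mathsf S(B_\ell(x))\le c\,\theta^{\frac\kappa{n(p-1)}}\big(\mathsf S(B)+\ell\,\mathsf T(B)\big)$. We fix $\theta$, independently of $Q$, so small that
\begin{equation}\label{eq:locS}
 \mathsf S(B_\ell(x))\le2^{-n-1}\mathsf S(B_{2\ell}(x))+\ell\,\mathsf T(B_{2\ell}(x)).
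\end{equation}
Since $\zeta$ vanishes on at least half of $B$, \eqref{eq:SP} also gives
\begin{equation}\label{eq:locP}
 \int_{B_{2\ell}(x)}\zeta^p\,d\mu\le c\,\ell^p\int_{B_{2\ell}(x)}|\nabla\zeta|^p\,d\mu.
\end{equation}

\textbf{Step 2.} \emph{Good spheres.} Let $\cD:=\{x\in B_{3/2}:|U\cap B_{2\ell}(x)|>\theta|B_{2\ell}|\}$. A maximal disjoint family of balls $B_{2\ell}(x)$ with $x\in\cD$ has at most $c|U|\ell^{-n}$ members, and the doubled balls cover $\cD$. Call a radius $\rho\in(r_{j+1},r_{j+1}+\frac1{4J})$ \emph{good} if $\dist(\partial B_\rho,\cD)>L\ell$. The other radii in this interval have measure at most
\[
 c|U|\ell^{-n}\cdot L\ell\le cQ^{-\gamma+(n-1)a+\varepsilon}=cQ^{-\varepsilon}.
\]
For large $Q$, the good radii therefore have measure at least $\frac1{8J}$, and also $L\ell\le\frac1{4J}$. Let $\cG$ be the union of the good spheres. There is a radial Lipschitz function $\eta$, equal to $1$ on $B_{r_{j+1}}$ and supported in $B_{r_j}$, with $|\nabla\eta|\le8J\,\mathbf 1_\cG$. By \eqref{eq:C1} for $v_{j+1}$ and H\"older's inequality,
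\begin{equation}\label{eq:Ij1}
 I_{j+1}\le c\int_{\cG\cap\{\zeta=1\}}g^{p-2}\,d\mu\le c\,\mathsf S(\cG)^{\frac{p-2}{p-1}}\Big(\int_\cG\zeta^p\,d\mu\Big)^{\frac1{p-1}}.
\end{equation}

\textbf{Step 3.} \emph{Proof of \eqref{eq:rec}.} Let $\cG_0:=\cG$, and let $\cG_i$ be the open $3i\ell$-neighborhood of $\cG$ for $i\ge1$. Suppose that $3(i+1)\le L$ and $\dist(x,\cG)<(3i+1)\ell$. Then $x\notin\cD$ and $B_{2\ell}(x)\subset\cG_{i+1}\subset B_{r_j}$, so \eqref{eq:locS} and \eqref{eq:locP} hold. Integrating \eqref{eq:locS} over these $x$ and using Fubini's theorem and \eqref{eq:mass}, we find
\[
 \mathsf S(\cG_i)\le\tfrac12\mathsf S(\cG_{i+1})+c\,\ell QI_j.
\]
We iterate this $\lfloor L/3\rfloor$ times. Since $\ell Q\ge1$, the result is
\[
 \mathsf S(\cG)\le c\,\ell QI_j+c\,2^{-L/3}Q^{p-1}\le c\,\ell Q\big(I_j+2^{-L/3}Q^p\big).
\]
Integrating \eqref{eq:locP} in the same way with $i=0$ gives $\int_\cG\zeta^p\,d\mu\le c\,\ell^pI_j$. Insert both bounds into \eqref{eq:Ij1}. This proves \eqref{eq:rec}, because
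\[
 (\ell Q)^{\frac{p-2}{p-1}}\,\ell^{\frac p{p-1}}=\ell^2Q^{\frac{p-2}{p-1}}=Q^{-\delta}.
\]

\textbf{Step 4.} \emph{Conclusion.} By \eqref{eq:I0}, \eqref{eq:rec} and the choice of $J$ and $L$,
\[
 I_J\le cQ^{p-J\delta}+c\,2^{-L/3}Q^p=o(Q^{-np})\qquad\text{as }Q\to\infty.
\]
For large $Q$, the function $v_J=(z-\frac14)_+$ vanishes on at least half of $B_1=B_{r_J}$. So \eqref{eq:SP} gives
\begin{equation}\label{eq:start}
 \mu(B_1\cap\{z>\tfrac12\})\le c\int_{B_1}|\nabla v_J|^p\,d\mu\le cI_J=o(Q^{-np}).
\end{equation}
Now let $b_i:=\frac34-2^{-i-2}$, $\rho_i:=\frac12+2^{-i-1}$ and $m_i:=\mu(B_{\rho_i}\cap\{z>b_i\})$. Let $v:=(z-b_i)_+$, and let $\eta$ be a cut-off function between $B_{\rho_{i+1}}$ and $B_{\rho_i}$. By \eqref{eq:SP} and \eqref{eq:C2},
\[
 2^{-(i+3)(p+2)}m_{i+1}^{1/\chi}\le c\int|\nabla(\eta v^{1+2/p})|^p\,d\mu\le c\,2^{ip}Q^pm_i.
\]
As $\chi/(\chi-1)=n$, this recursion forces $m_i\to0$ once $m_0\le c^{-1}Q^{-np}$; see \cite[Lemma~7.1]{Giu}. By \eqref{eq:start}, that condition holds for $Q\ge Q_0$. Hence $z\le\frac34$ in $B_{1/2}$.
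\end{proof}

\subsection{Decay of the Oscillation}

\begin{proposition}[Decay estimate]\label{prop:osc}
For each $\nu\in(0,1)$ there is $\tau\in(0,1)$, with the same dependence as $c$, such that the following holds. Let $u$ be a bounded solution in $B_R(x_0)$ relative to $\Omega$. Suppose that either $B_R(x_0)\subset\Omega$, or $|B_r(x_0)\setminus\Omega|\ge\nu|B_r|$ for all $r\le R$. Then
\[
 \osc_{B_{\tau R}(x_0)}u\le\tfrac12\osc_{B_R(x_0)}u.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{A limit of convex hulls.} Suppose that the claim fails. Then there are solutions $u_m$ with oscillation $1$ on $B_1$ and more than $\frac12$ on $B_{8^{-m}}$. Their weights and domains may vary, but $\Lambda$, $\nu$ and the bound for the Muckenhoupt constant are fixed. We may assume that all $u_m$ satisfy the same alternative.

The closed convex hulls of the essential ranges of $u_m$ on $B_{8^{-i}}$, $0\le i\le m$, are nested, and their mean widths lie in $[0,1]$. So two consecutive mean widths differ by at most $1/m$. After a dilation, the corresponding hulls $K_m\supset K_m'$ belong to the balls $B_4$ and $B_{1/2}$. We have $0\in K_m$, after subtracting a constant in the interior case.

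Let $\pi_m$ be the image under $u_m$ of normalized Lebesgue measure on $B_2$. Along a subsequence, $K_m\to K$ and $K_m'\to K'$ in the Hausdorff distance, and $\pi_m\to\pi$ weakly, where $\pi$ is a probability measure on $K$. The convex sets $K'\subset K$ have the same mean width, so
\begin{equation}\label{eq:KK}
 K'=K,\qquad \diam K\ge\tfrac12.
\end{equation}
In the boundary case, $\pi(\{0\})\ge\nu$. In the interior case, if $\pi$ is a Dirac mass, we move it to $0$ by subtracting another constant. Thus in all cases $0\in K$ and $\pi(\{y\})<1$ for every $y\ne0$.

Let $h_m$ and $h$ be the support functions of $K_m$ and $K$. For fixed $e$ and $t$, every neighborhood of $K(e,t)$ contains $K_m(e,t)$ for large $m$. Hence
\begin{equation}\label{eq:usc}
 \limsup_{m\to\infty}\diam K_m(e,t)\le\diam K(e,t),\qquad
 \limsup_{m\to\infty}\pi_m(K_m(e,t))\le\pi(K(e,t)).
\end{equation}

\textbf{Step 2.} \emph{Vertices $y\ne0$ carry no mass.} Choose a unit vector $e$ in the interior of the normal cone of such a vertex. There is $C_0$ with
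\[
 |y'-y|\le C_0\,w(y')\quad\text{for }y'\in K,\qquad\text{where }w(y'):=h(e)-y'\cdot e.
\]
Taking $y'=0$ shows $h(e)>0$. Let $0<2t<h(e)$ and $w_m:=h_m(e)-u_m\cdot e$. For large $m$ we have $h_m(e)\ge2t$ and, by \eqref{eq:usc}, $\diam K_m(e,2t)\le(4C_0+2)t$. So \eqref{eq:cap} holds on $B_4$ with depth $2t$ and $Q=2C_0+1$. The rescaled form of \eqref{eq:C2} with $k=0$ gives
\[
 \int_{B_2\cap\{w_m<t\}}|\nabla u_m|^p\,d\mu_m\le Ct^p\mu_m(B_2),
\]
where $C$ is independent of $t$ and $m$.

Let $A_m:=B_2\cap\{t/2<w_m<t\}$. Apply the unweighted $L^1$ Poincar\'e inequality to $w_m$ truncated at the levels $t/2$ and $t$. With \eqref{eq:Ap} and H\"older's inequality we obtain
\begin{align*}
 t\,|B_2\cap\{w_m\le t/2\}|\,|B_2\cap\{w_m\ge t\}|
 &\le c\int_{A_m}|\nabla u_m|\,dx\\
 &\le Ct\Big(\frac{\mu_m(A_m)}{\mu_m(B_2)}\Big)^{1/p}\le Ct\,|A_m|^{\kappa/p}.
\end{align*}
Letting $m\to\infty$ yields
\[
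 \pi(\{w<t/2\})\,\pi(\{w>t\})\le C\,\pi(\{t/2\le w\le t\})^{\kappa/p}.
\]
As $t\to0$ we get $\pi(\{y\})\big(1-\pi(\{y\})\big)=0$. By Step~1, $\pi(\{y\})=0$.

\textbf{Step 3.} \emph{Contradiction.} Let $\gamma$ and $Q_0$ be as in Proposition~\ref{prop:cap}. By Step~2 and Lemma~\ref{lem:caps} there are a unit vector $e$ and $t\in(0,h(e))$ with
\[
 |B_2|\,\pi(K(e,t))<Q^{-\gamma},\qquad Q:=Q_0\,Q(e,t).
\]
By \eqref{eq:usc}, Proposition~\ref{prop:cap} applies to $u_m$ for large $m$, with these $e,t,Q$ and with $h_m(e)$ in place of $h$. Therefore $y\cdot e\le h_m(e)-t/4$ on $K_m'$. In the limit, $y\cdot e\le h(e)-t/4$ on $K'$, which contradicts \eqref{eq:KK}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:loc} and Corollary \ref{cor:four}}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Lemma~\ref{lem:bdd} bounds $u$ on $B_{R/2}$. Iterating the interior case of Proposition~\ref{prop:osc}, say with $\nu=\frac12$, gives \eqref{eq:loc} for any $\alpha\in(0,1)$ with $\tau^\alpha\ge\frac12$. For a bounded entire solution, let $R\to\infty$.
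\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
If $2<p<4$ and $n\le4$, then \eqref{eq:range} holds and Theorem~\ref{thm:loc} applies. If $p=2$, apply \cite{DG57} to each component. If $p\ge4$, then $p\ge n$. Gehring's lemma gives $u\in W^{1,q}_{\mathrm{loc}}$ for some $q>p$ \cite[Chapter~6]{Giu}, and Morrey's embedding concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:glob}}

\begin{proof}[Proof of Theorem \ref{thm:glob}]
Fix $x\in\R^n$. Balls without a specified center are centered at $x$, and
\[
 \Phi(w,r):=r\Big(\fint_{B_r}|\nabla w|^p\,d\mu\Big)^{1/p}.
\]

\textbf{Step 1.} We claim that there is $\alpha\in(0,1)$ such that every solution $w$ in $B_R$ relative to $\Omega$ satisfies
\begin{equation}\label{eq:decay}
 \Phi(w,r)\le c\,(r/R)^\alpha\,\Phi(w,R)\qquad\text{for }0<r\le R.
\end{equation}
Since $\mu$ is doubling, we may assume $r\le R/32$.

First, $\osc_{B_{R/16}}w\le c\,\Phi(w,R)$. Indeed, if $B_{R/8}$ does not meet $\partial\Omega$, then either $w=0$ there, or we apply Lemma~\ref{lem:bdd} and \eqref{eq:SP} to $w$ minus its mean. If $B_{R/8}$ contains a point $x'\in\partial\Omega$, we apply them to $w$ on $B_{R/2}(x')$, where $w$ vanishes on a fraction $\nu$ of the ball.

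Second, let $\rho\le R/16$. If $B_{\tau\rho/4}$ does not meet $\partial\Omega$, then either $w=0$ there or Proposition~\ref{prop:osc} applies to this ball. If it contains a point $x'\in\partial\Omega$, the proposition applies to $B_{\rho/2}(x')\subset B_\rho$. In every case
\[
 \osc_{B_{\tau^2\rho/4}}w\le\tfrac12\osc_{B_\rho}w.
\]

Third, $\Phi(w,r)\le c\osc_{B_{2r}}w$ by Lemma~\ref{lem:bdd}. Here we subtract a constant if $B_{2r}\subset\Omega$; otherwise $0$ lies in the essential range of $w$ on $B_{2r}$. These three facts give \eqref{eq:decay} with $(\tau^2/4)^\alpha=\frac12$.

\textbf{Step 2.} Given $R>0$, let $w\in u+W^{1,p}_{0,\omega}(\Omega\cap B_R)$ minimize $\int_{B_R}|\bM\nabla w|^p\,dx$. Then $w$ is a solution in $B_R$ relative to $\Omega$. Test both systems with $u-w$. Since $p\ge2$,
\[
 \int_{B_R}|\nabla u-\nabla w|^p\,d\mu\le c\int_{B_R}|F|^{p-1}|\nabla u-\nabla w|\,d\mu.
\]
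Hence $\Phi(u-w,R)\le cR^\beta\|F\|_{(\beta)}$. By \eqref{eq:decay} and doubling, for $\sigma\in(0,1)$,
\[
 \Phi(u,\sigma R)\le c\,\sigma^\alpha\Phi(u,R)+c(\sigma)R^\beta\|F\|_{(\beta)}.
\]
Fix $\sigma$ with $c\,\sigma^\alpha\le\frac12\sigma^\beta$. If $B_R\supset\Omega$, then $w=0$ and so $\Phi(u,R)\le cR^\beta\|F\|_{(\beta)}$. Iterating downwards from such radii gives $\Phi(u,r)\le c\,r^\beta\|F\|_{(\beta)}$ for all $r>0$, with $c$ now depending on $\beta$. Since $x$ was arbitrary, this is the gradient bound in \eqref{eq:glob}.

Finally, \eqref{eq:Ap} yields $\fint_{B_r}|\nabla u|\,dx\le c\,r^{\beta-1}\|F\|_{(\beta)}$ for all balls. Morrey's Dirichlet growth theorem gives the H\"older bound.
\end{proof}

\section{Sharpness and the Role of the Assumptions}\label{sec:sharp}

\subsection{Sharpness of the Conclusions}
The following vectorial version of Meyers' example \cite{Mey} shows that the H\"older exponent must depend on $\Lambda$. It also shows that our theorems cannot be deduced from higher integrability of the gradient.

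\begin{example}
Write $x=(x',x'')\in\R^k\times\R^{n-k}$ with $2\le k\le n$. Let $\alpha\in(0,1)$ satisfy $(p-1)(1-\alpha)<k-1$, and define $u$ and $b>0$ by
\[
 u(x):=|x'|^{\alpha-1}x',\qquad (k-1)b^2:=\alpha\big(k-1-(p-1)(1-\alpha)\big).
\]
Let $\bM$ multiply the vectors of $\R^k\times\{0\}$ that are orthogonal to $x'$ by $b$, and fix their orthogonal complement. Then $|\bM\nabla u|$ is a constant multiple of $|x'|^{\alpha-1}$. In polar coordinates, \eqref{eq:hom} reduces for $x'\ne0$ to the definition of $b$. The flux through $\{|x'|=r\}$ is of order $r^{k-1-(p-1)(1-\alpha)}$, which tends to zero, and $p(1-\alpha)<k$. So $u$ is a weak solution in $\R^n$.

For $k=n\ge p$, every $\alpha\in(0,1)$ is admissible. Thus the exponent in Theorem~\ref{thm:loc} cannot be independent of $\Lambda$. For $n=4$, $k=3$ and $2<p<\frac{11}3$, we may take $\alpha=\frac14$. Then $\nabla u\notin L^4_{\mathrm{loc}}(\R^4)$, although Corollary~\ref{cor:four} applies.
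\end{example}

\subsection{Comparison with the Smallness Conditions}
By the John--Nirenberg inequality, $\omega^p\in\cA_{p/2}$ holds if $|\log\omega|_{\mathrm{BMO}(\R^n)}\le\delta(n,p)$. It also holds for many weights of large oscillation, such as $\omega^p=|x|^s$ with $-n<s<n(p-2)/2$. Unlike the condition on $\log\bM$ in \cite{BBDL,BDGP}, it does not restrict the oscillation of $\bM/\omega$. It is, however, stronger than the condition $\omega^p\in\cA_p$, which suffices for continuity when $N=1$.

The class $\cA_{p/2}$ and the bound $p\le4$ come from estimating the curl in $L^{p/2}(\mu)$. The inequality $(n-3)(p-2)<2$ is used only to obtain $\gamma<1$ in Proposition~\ref{prop:cap}. We have not proved that these restrictions are optimal, and the range $1<p<2$ is not treated here.

\begin{thebibliography}{BBDL23}
\small

\bibitem[BBDL23]{BBDL} A.~Kh. Balci, S.-S. Byun, L.~Diening and H.-S. Lee, \emph{Global maximal regularity for equations with degenerate weights}, J. Math. Pures Appl. 177 (2023).

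\bibitem[BDGP22]{BDGP} A.~Kh. Balci, L.~Diening, R.~Giova and A.~Passarelli di Napoli, \emph{Elliptic equations with degenerate weights}, SIAM J. Math. Anal. 54 (2022).

\bibitem[BDNS25]{BDNS} L.~Behn, L.~Diening, S.~Nowak and T.~Scharle, \emph{The De Giorgi method for local and nonlocal systems}, J. Lond. Math. Soc. (2025).

\bibitem[BS21]{BS} P.~Bella and M.~Sch\"affner, \emph{Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations}, Comm. Pure Appl. Math. 74 (2021).

\bibitem[BG89]{BG} L.~Boccardo and T.~Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).

\bibitem[Caf82]{Caf} L.~A. Caffarelli, \emph{Regularity theorems for weak solutions of some nonlinear systems}, Comm. Pure Appl. Math. 35 (1982).

\bibitem[DG57]{DG57} E.~De Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino 3 (1957).

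\bibitem[DG68]{DG68} E.~De Giorgi, \emph{Un esempio di estremali discontinue per un problema variazionale di tipo ellittico}, Boll. Un. Mat. Ital. 1 (1968).

\bibitem[DHM97]{DHM} G.~Dolzmann, N.~Hungerb\"uhler and S.~M\"uller, \emph{The $p$-harmonic system with measure-valued right hand side}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).

\bibitem[FKS82]{FKS} E.~B. Fabes, C.~E. Kenig and R.~P. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982).

\bibitem[Giu03]{Giu} E.~Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem[Gra14]{Gra} L.~Grafakos, \emph{Classical Fourier Analysis}, third edition, Springer, 2014.

\bibitem[GW26]{GW} T.~Guan and L.~Wang, \emph{Boundary $C^{1,\alpha}$ regularity of the $p$-Laplace system}, arXiv:2612.23646.

\bibitem[HKM93]{HKM} J.~Heinonen, T.~Kilpel\"ainen and O.~Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

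\bibitem[Kin97]{Kin} J.~Kinnunen, \emph{The Hardy--Littlewood maximal function of a Sobolev function}, Israel J. Math. 100 (1997).

\bibitem[MS99]{MS} V.~Maz'ya and T.~Shaposhnikova, \emph{On pointwise interpolation inequalities for derivatives}, Math. Bohem. 124 (1999).

\bibitem[Mei82]{Mei} M.~Meier, \emph{Boundedness and integrability properties of weak solutions of quasilinear elliptic systems}, J. Reine Angew. Math. 333 (1982).

\bibitem[Mey63]{Mey} N.~G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem[Ok26]{Ok} J.~Ok, \emph{Regularity of elliptic systems with Uhlenbeck structure}, arXiv:2611.08635.

\bibitem[Uhl77]{Uhl} K.~Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977).

\end{thebibliography}

\end{document}
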